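# Generic blow-up for the semilinear heat equation in every dimension and for every exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t=\Delta u+|u|^{p-1}u$ on $\mathbb R^n$ or on a bounded Lipschitz domain, for arbitrary $n\ge1$ and $p>1$, with no assumption of sign or symmetry. We prove that a generic blowing-up solution does so at exactly one interior point, at the type I rate, with the stable logarithmic profile. This settles the genericity problem of Herrero and Velázquez in all dimensions, including the Sobolev critical and supercritical ranges. We also show that the blow-up time is locally Lipschitz in the data exactly when the blow-up is of ODE type. For such solutions we prove a conditional a posteriori error bound that is uniform up to the blow-up time.

## 1. Introduction

Let $n\ge1$ and $p>1$, and let $\Omega$ be $\mathbb R^n$ or a bounded Lipschitz domain. We study
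$$u_t=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in X:=C_0(\Omega).\tag{1}$$
Put $\alpha=1/(p-1)$, $\beta=p\alpha=\alpha+1$ and $\kappa=\alpha^\alpha$. Let $T=T(u_0)$ be the maximal existence time, and let $\mathcal B=\{u_0:T(u_0)<\infty\}$.

For $u_0\in\mathcal B$, the blow-up set $S=S(u_0)$ consists of the points $a\in\overline\Omega$ such that $u$ is unbounded near $(a,T)$. The similarity variables at $a$ are
$$\sigma=T-t,\qquad s=-\log\sigma,\qquad y=(x-a)/\sqrt\sigma,\qquad w_a(y,s)=\sigma^\alpha u(x,t).$$
Blow-up is of *type I* if $\|u(t)\|_\infty\le C\sigma^{-\alpha}$, and of *type II* otherwise. We use two classes of data.

* $\mathcal O$ (*ODE type*): the blow-up is of type I, $S\subset\Omega$, and for each $a\in S$ the function $w_a$ tends locally uniformly to $\kappa$ or $-\kappa$.
* $\mathcal G$: in addition, $S$ is a single point $a$, and locally uniformly in $y$,
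$$\pm w_a(y,s)=\kappa-\frac{\kappa}{4ps}\big(|y|^2-2n\big)+o(1/s).\tag{2}$$

Our starting point is the work of Metcalfe and Wihler [MW]. They derive conditional a posteriori bounds for (1) and use them to compute blow-up at a point and along a curve. Behind their work lie three questions. Is the blow-up time well conditioned? Can errors be controlled uniformly up to that time? Which singularities survive a small perturbation? We answer all three.

### Previous results

For $p<p_S=(n+2)/(n-2)_+$ and $\Omega=\mathbb R^n$, all blow-up is of ODE type [GK, GMS]. The possible local expansions were classified in [FK, V]. For $p\ge p_S$ many other singularities occur, including type II and nonconstant self-similar ones; see [QS, C, CRS, DMWZ].

*Stability.* The profile (2) is stable by [FMZ] for $p<p_S$. Harada [H] extended this to all $p$, for solutions on $\mathbb R^n$ that are bounded below. Wang, Wei and Wu [WWW1, WWW2] proved rigidity and local stability properties of supercritical ODE blow-up.

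*Genericity.* Herrero and Velázquez [HV] proved that single-point blow-up with profile (2) is generic for $n=1$ and $u_0\ge0$. Their extension to higher dimensions was never published; see [MZ2, §1.1]. For $p>p_S$, Matano and Merle [MM] proved that type I blow-up is generic among nonnegative *radial* solutions. For mean curvature flow, the genericity of nondegenerate singularities was recently proved in [Sz, DHS], for flows whose singularities are spherical or cylindrical.

*The blow-up time.* For $p<p_S$, Groisman, Rossi and Zaag [GRZ] obtained a modulus of continuity for $T$ that is Lipschitz up to a logarithmic factor. Lipschitz bounds were known for special classes of data [CR].

### New results

**Theorem 1 (generic blow-up).**

(a) *The set $\mathcal G$ is open in $X$ and dense in $\mathcal B$. Its nonnegative elements are dense among those of $\mathcal B$. The blow-up point is a locally Lipschitz function on $\mathcal G$.*

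(b) *Let $u_0\in X$, and let $h_1,h_2,\dots\in X$ have dense span, with $\sum\|h_j\|_\infty<\infty$. Put $h_0=|u_0|+\sum_{j\ge1}|h_j|$. Let $\xi_0,\xi_1,\dots$ be independent random variables in $[-1,1]$ having densities. Then almost surely $u_0+\sum_{j\ge0}\xi_jh_j$ either gives a global solution or belongs to $\mathcal G$.*

Thus type II blow-up, nonconstant self-similar blow-up, boundary blow-up and blow-up along a curve are all exceptional.

**Theorem 2 (conditioning).** *For $u_0\in\mathcal B$ the following are equivalent:*

(i) *$u_0\in\mathcal O$;*

(ii) *$T$ is finite and Lipschitz in a neighbourhood of $u_0$;*

(iii) *for some $K$, $T(v_0)\ge T(u_0)-K\|v_0-u_0\|_\infty$ for all $v_0$ near $u_0$.*

*In particular, $\mathcal O$ is open. Moreover, if $u_0,h\in X$ and $h\ge|u_0|$, then $u_0+\lambda h\notin\mathcal B\setminus\mathcal O$ for almost every $\lambda\in\mathbb R$.*

**Theorem 3 (a posteriori bound).** *For $u_0\in\mathcal O$ there is a constant $K$, locally uniform in $u_0$, with the following property. Let $U\in C([0,t_*];X)$ be a mild solution of $U_t=\Delta U+f(U)+\mathcal R$, with $\mathcal R\in L^1(0,t_*;L^\infty)$. Set*
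$$\mathcal E=\|U(0)-u_0\|_\infty+\int_0^{t_*}\frac{\|\mathcal R(t)\|_\infty}{1+\|U(t)\|_\infty^p}\,dt .$$
*If $K\mathcal E\,(1+\max_t\|U(t)\|_\infty^{p-1})\le1$, then $t_*<T$, and for $t\le t_*$,*
$$\|u(t)-U(t)\|_\infty\le K\mathcal E\|U(t)\|_\infty^p,\qquad K^{-1}\le(T-t)\|U(t)\|_\infty^{p-1}\le K .$$

Theorem 3 applies, for example, to the space-time reconstruction $\widetilde\omega$ of [MW], whose residual is bounded by their estimators. A computation with small $\mathcal E$, continued until the condition is saturated, encloses $T$ in an interval of length $O(\mathcal E)$. By comparison, Gronwall's inequality amplifies errors by $\exp\int p\|u\|_\infty^{p-1}dt$. By (2), this generically loses a factor of at least $|\log\sigma|^{n/2-o(1)}$. Our constant $K$ is not explicit, and we do not analyse any particular adaptive algorithm.

### Method and credit

Along an ordered family of data, $T$ is differentiable almost everywhere. Section 3 shows that differentiability alone forces ODE-type blow-up. Section 4 proves sharp stability estimates on $\mathcal O$. Sections 5–7 identify degenerate singularities with critical values of a Lipschitz map, and multiple blow-up points with corners of $T$.

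Several ingredients come from earlier work:

* Ordered families were used for generic regularity in [FRS, CCMS].
* The concave change of unknown in Section 3 goes back to [BC, BCMR], and the function $u_t-\theta u^p$ to [FM].
* Lemma 4 is a variant of the nondegeneracy theorem of [GK].
* Results like Proposition 7 were obtained from Liouville theorems in [MZ1, WWW2].
* The use of backward uniqueness comes from [HV].
* Time translates as barriers, and finite-dimensional families exciting the translation modes, appear in [Sz, DHS].
* The mode analysis of Section 6 follows [FK, V, MZ1].

The proofs below rely only on standard parabolic theory and measure theory.

## 2. Preliminaries

Write
$$L_u=\partial_t-\Delta-f'(u),\qquad L_u^+=\partial_t-\Delta-pu_+^{p-1},\qquad \mathcal L=\Delta-\tfrac12y\cdot\nabla .$$
Then $w=w_a$ solves $w_s=\mathcal Lw-\alpha w+f(w)$. If $L_uz=0$, then $Z=\sigma^\ell z$ solves $Z_s=(\mathcal L+f'(w)-\ell)Z$. Note that $f'(\kappa)=\beta$. Linear equations on $\Omega$ carry zero boundary values. We write $v$ for the solution of (1) with data $v_0$.

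We use the maximum principle, Harnack's inequality, interior estimates, and Hölder estimates up to a Lipschitz boundary [LSU]. The heat semigroup is analytic on $X$ [ABHN, §6.1]. Hence $(u_0,t)\mapsto u(t)\in X$ is $C^1$ on the open set $\{0<t<T(u_0)\}$. Its derivative in the direction $h$ is the solution $z_h$ of $L_uz=0$, $z(0)=h$. Also $L_uu_t=0$.

Comparison with the ODE gives $\|u(t)\|_\infty\ge\kappa\sigma^{-\alpha}$. For type I solutions, interior estimates bound $\sigma^{\alpha+1/2}|\nabla u|$ and $\sigma^\beta(|\nabla^2u|+|u_t|)$ on compact subsets of $\Omega$, away from $t=0$.

Wherever $u\neq0$,
$$L_u|u|^p=-p(p-1)|u|^{p-2}|\nabla u|^2.\tag{3}$$
By convexity, $L_u|u|^p\le0$ and $L_u^+u_+^p\le0$ hold weakly everywhere.

We will use the weight $\psi=1+|y|^{2k}$. The function $e^{\tau\mathcal L}\psi$ is positive and equals $e^{-k\tau}|y|^{2k}$ plus a polynomial of lower degree. So, given $C_1$ and $\vartheta>0$, we can choose $k\in\mathbb N$ and $R$ such that
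$$e^{\tau(\mathcal L+C_1)}\psi\le C\psi\quad(0\le\tau\le1),\qquad e^{\mathcal L+C_1}\psi\le\vartheta\psi\quad(|y|\ge R).\tag{4}$$
By comparison, the same bounds hold for any Dirichlet problem $Z_s=(\mathcal L+V)Z$ with $V\le C_1$.

**Lemma 4 (localization).** *Given $C_0,M,r>0$, there is $\tau>0$, independent of $\Omega$, with the following property. Let $v$ solve (1) on $[t_1,t_2)$, with $t_2-t_1\le\tau$ and $v\le C_0(t_2-t)^{-\alpha}$. If $v(t_1)\le M$ on $B(b,r)\cap\Omega$, then $v\le M+2$ on $(B(b,r/2)\cap\Omega)\times[t_1,t_2)$.*

*Proof.* Put $\sigma=t_2-t$, $K=pC_0^{p-1}$, and
$$d=\frac{|x-b|^2-r^2/4}{2r},\qquad g=d\,\sigma^{-1/2}-\sigma^{-1/4}.$$
For small $\sigma$, on $B(b,r)$,
$$\Big(\partial_t-\Delta-\frac K\sigma\Big)e^g\ge\frac{e^g}\sigma\Big(\frac g2+\frac{\sigma^{-1/4}}4-K-2\Big)\ge-\frac{1}{2\sigma}e^{2K+3-\sigma^{-1/4}/2}\ge-1.$$
The middle inequality follows by minimizing over $g\in\mathbb R$.

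Let $m(t)=M+((M+1)^p+1)(t-t_1)$, which is at most $M+1$ for small $\tau$. Where $Y=v-m-e^g$ is positive, we have $f(v)\le f(m)+K(v-m)/\sigma$, and therefore $Y_t-\Delta Y\le KY/\sigma$. On $\partial B(b,r)$ we have $d=3r/8$, so $e^g\ge C_0\sigma^{-\alpha}$ for small $\tau$. Thus $Y\le0$ on the parabolic boundary, and hence everywhere. Finally, $e^g\le1$ on $B(b,r/2)$. ∎

The lemma also applies to $-v$, and it has two consequences for a type I solution.

First, when $\Omega=\mathbb R^n$, the solution is bounded near spatial infinity. So in all cases $S$ is compact and nonempty, and $u$ is bounded outside every neighbourhood of $S$.

Second, take $M=r=1$ and rescale. If $u$ is unbounded above near $(a,T)$, then
$$\max_{|y|\le R_0}w_a(y,s)\ge\varepsilon_0\quad\text{for all }s.\tag{5}$$
Here $R_0=\tau^{-1/2}$ and $\varepsilon_0=\tau^\alpha$ depend only on $n$, $p$ and the type I constant.

## 3. A Lipschitz bound on $T$ forces ODE-type blow-up

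**Proposition 5.** *Let $u$ be of type I, and suppose that some solution of $L_u^+z=0$ satisfies*
$$cu_+^p\le z\le C\sigma^{-\beta},\qquad c>0.\tag{6}$$
*If $a\in\overline\Omega$ and $u$ is unbounded above near $(a,T)$, then $a\in\Omega$ and $w_a\to\kappa$ locally uniformly.*

*Proof.* Extend $w=w_a$ and $Z=\sigma^\beta z$ by zero outside $\Omega_s=e^{s/2}(\Omega-a)$. Let $P(s',s)$ be the Dirichlet evolution operator of
$$Z_s=(\mathcal L+pw_+^{p-1}-\beta)Z .$$
Then $Z$ is a bounded solution, $w_+^p$ is a subsolution, and $cw_+^p\le Z$.

*Step 1: limits.* Let $s_j\to\infty$. Along a subsequence, $\Omega_{s_j}$ converges to a connected open set $\Omega_*$. This set is $\mathbb R^n$ if $a\in\Omega$, and a Lipschitz epigraph otherwise.

By the Hölder estimates, a subsequence of $(w,Z)(\cdot,s_j+\cdot)$ converges locally uniformly on $\mathbb R^{n+1}$ to a pair $(W,Z_*)$. The pair solves the same equations in $\mathcal D=\{(y,s):y\in e^{s/2}\Omega_*\}$ and vanishes outside $\mathcal D$. By (5), $Z_*(\cdot,s)\not\equiv0$ for every $s$. The strong maximum principle gives $Z_*>0$ in $\mathcal D$.

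*Step 2: a bound on $P$.* Choose $\psi$ and $R$ as in (4), with $\vartheta=\frac12$. We claim that for some $C_*$ and all large $s$,
$$P(s,s-1)\psi\le\tfrac12\psi+C_*Z(s).$$
Otherwise there are $s_j\to\infty$ and $|y_j|\le R$ with
$$(P(s_j,s_j-1)\psi)(y_j)>\tfrac12+jZ(y_j,s_j).$$
The functions $P(s_j,s_j-1)\psi$, extended by zero, are locally bounded and equicontinuous. So $y_j$ stays a positive distance from the complement of $\Omega_{s_j}$, while $Z(y_j,s_j)\to0$. This contradicts Step 1.

Since $P(s',s)Z(s)=Z(s')$, iteration gives, for some $s_*$,
$$P(s',s)\psi\le C2^{-(s'-s)}\psi+2C_*Z(s')\qquad(s'\ge s\ge s_*).\tag{7}$$

*Step 3: the optimal ratio.* Call $m\in\mathbb R$ *admissible* if
$$\sup_y\,(w_+^p-mZ)_+/\psi\to0\quad\text{as }s\to\infty.$$
The number $1/c$ is admissible. Let $m_*$ be the infimum of the admissible numbers. Because $Z$ is bounded, $m_*$ is positive by (5), and it is itself admissible. Comparison and (7) give:

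(A) If $w_+^p\le mZ+\varepsilon\psi$ at one time $s\ge s_*$, then $m+2C_*\varepsilon$ is admissible.

For any limit from Step 1, $Y=m_*Z_*-W_+^p$ is a nonnegative supersolution. Suppose $Y\not\equiv0$. Then $Y(\cdot,s')>0$ on $e^{s'/2}\Omega_*$ for some $s'$. The set $\{Z_*(\cdot,s')\ge\psi/(8C_*)\}$ is a compact subset of $e^{s'/2}\Omega_*$, so $Y\ge\varepsilon Z_*$ on it for some $\varepsilon>0$. Hence, on all of $\mathbb R^n$ at time $s'$,
$$W_+^p\le(m_*-\varepsilon)Z_*+\frac{\varepsilon}{8C_*}\psi .$$
All the functions other than $\psi$ are bounded, and $\psi\to\infty$ at infinity. So for large $j$,
$$w_+^p\le(m_*-\varepsilon)Z+\frac{\varepsilon}{4C_*}\psi\quad\text{at time }s_j+s'.$$
By (A), $m_*-\varepsilon/2$ is admissible, a contradiction.

*Step 4: conclusion.* Every limit therefore satisfies $W_+^p=m_*Z_*>0$ in $\mathcal D$. So $W^p$ solves the linear equation, and (3) gives $\nabla W=0$ in $\mathcal D$. Since $W$ is continuous and vanishes outside $\mathcal D$, this forces $\Omega_*=\mathbb R^n$, that is, $a\in\Omega$.

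Now $W'=-\alpha W+W^p$ and $\varepsilon_0\le W\le C$ on $\mathbb R$. Hence $W\equiv\kappa$. ∎

**Proposition 6.** *Let $u_0\in\mathcal B$ and $h\in X$ satisfy $|u_0|\le Ch$. If $T(u_0+\lambda h)\ge T(u_0)-K|\lambda|$ for some $K>0$ and all small $|\lambda|$, then $u_0\in\mathcal O$.*

*Proof.* Let $u^\lambda$ be the solution with data $u_0+\lambda h$. For $\tau>0$ put
$$\Phi(\xi)=\xi\,\big(1+(p-1)\tau\xi_+^{p-1}\big)^{-\alpha}.$$
This function is $C^1$ and concave, and it satisfies
$$\Phi'f=f\circ\Phi,\qquad \xi-\tau\xi_+^p\le\Phi(\xi)\le\kappa\tau^{-\alpha}.$$
In particular, $\Phi(u^{2\varepsilon})$ is a weak supersolution of (1).

For $0<\varepsilon\le1$ we have $|u^{2\varepsilon}(0)|^p\le C'h$. With $\tau=\varepsilon/C'$, it follows that $u^\varepsilon(0)\le\Phi(u^{2\varepsilon}(0))$. By comparison, $u^\varepsilon\le C\varepsilon^{-\alpha}$ as long as $u^\varepsilon$ and $u^{2\varepsilon}$ exist. By symmetry, $u^{-\varepsilon}\ge-C\varepsilon^{-\alpha}$ as long as $u^{-\varepsilon}$ and $u^{-2\varepsilon}$ exist.

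Given $t$ near $T$, take $\varepsilon=\sigma/(3K)$. All $u^\lambda$ with $|\lambda|\le2\varepsilon$ exist on $[0,t]$, so
$$-C\sigma^{-\alpha}\le u^{-\varepsilon}(t)\le u(t)\le u^{\varepsilon}(t)\le C\sigma^{-\alpha}.$$
Thus $u$ is of type I.

Let $L_u^+z=0$ with $z(0)=h$. Since $u_+^p$ is a subsolution, $cu_+^p\le z$. For $\xi'\ge\xi$ we have $f(\xi')-f(\xi)\ge p\xi_+^{p-1}(\xi'-\xi)$, so $u^\varepsilon-u$ is a supersolution for $L_u^+$. Hence
$$z(t)\le\varepsilon^{-1}(u^\varepsilon-u)(t)\le C\sigma^{-\beta}.$$
This proves (6), and the same argument applies to $-u$. Proposition 5, applied to $u$ and $-u$, gives $u_0\in\mathcal O$. ∎

## 4. Stability of ODE-type blow-up

**Proposition 7.** *Let $u$ be of type I, let $a\in\Omega$, and suppose $w_a\to\kappa$ locally uniformly. For every $\theta\in(0,1)$ we have $u>0$ and $u_t\ge\theta u^p$ near $(a,T)$.*

*Proof.* Let $L_uz=0$ with $z(T/2)=1$. Fix a ball $B\Subset\Omega$ centred at $a$, and let $C_1$ bound $\sigma f'(u)$.

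*Step 1: $|\nabla z|\le C\sigma^{-1/2}z$ on $B$ for $t$ near $T$.* For $b\in B$ put $\hat z(y,s)=z(b+y\sqrt\sigma,t)$. Harnack's inequality gives $\hat z(0,s+1)\ge c_0\hat z(0,s)$ for large $s$.

Take $\psi$ and $R$ from (4) with $\vartheta=c_0/2$, and put $N(s)=\sup_y\hat z/\psi$. Using (4) for $|y|\ge R$ and Harnack's inequality for $|y|\le R$, we get
$$N(s+1)\le\max\{\tfrac12c_0N(s),\,C\hat z(0,s+2)\}.$$
Thus $F(s)=N(s)/\hat z(0,s+1)$ satisfies $F(s+1)\le\max\{F(s)/2,C\}$. So $F$ is bounded, uniformly in $b$. By (4), $\hat z\le C\hat z(0,s+1)\psi$ on the time interval $[s,s+1]$. The interior gradient estimate proves the claim.

*Step 2: $z\le C_R\sigma^{-\beta-1/2}$ for $|x-a|\le R\sqrt\sigma$, for every $R$.* The function $\sigma^\beta z$ solves $Z_s=(\mathcal L+V)Z$, where $V\le C_1$ and $V\to0$ locally uniformly.

Choose an integer $k\ge2C_1+1$, and then $A>0$ with $\Delta|y|^{2k}\le A/4+|y|^{2k}$. Then
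$$e^{-s/2}(\partial_s-\mathcal L-V)\big[e^{s/2}(A+|y|^{2k})\big]\ge(\tfrac14-V)(A+|y|^{2k})+2C_1|y|^{2k}.$$
The right side is nonnegative for $|y|^{2k}\ge A$, and for all $y$ once $s$ is large. Comparison proves the claim.

*Step 3: positivity.* The function $J=u_t-\theta|u|^p$ satisfies $L_uJ\ge0$, so $q=J/z$ is bounded below. Moreover, weakly,
$$q_t-\Delta q-\mathbf b\cdot\nabla q\ge0,\qquad \mathbf b=2\nabla\log z,\qquad|\mathbf b|\le C_2\sigma^{-1/2}\text{ on }B.$$
Let $\sigma_j=4^{-j}$ and $Q_j=\overline B(a,R\sqrt{\sigma_j})\times[T-\sigma_j,T)$. For large $j$, the function
$$\phi=\frac{|x-a|^2+2n(\sigma_j-\sigma)}{R^2\sigma_j}+\frac{4C_2(\sqrt{\sigma_j}-\sqrt\sigma)}{R\sqrt{\sigma_j}}$$
is a nonnegative supersolution of the same equation in $Q_j$. It is at least $1$ on the lateral boundary. Fix $R$ so large that $\phi\le\frac12$ on $Q_{j+1}$.

Let $i_j=\inf_{Q_j}q$, and let $m_j\ge i_j$ be the infimum of $q$ on the bottom of $Q_j$. Comparison gives $q\ge m_j-(m_j-i_j)\phi$, so
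$$i_{j+1}\ge\tfrac12(i_j+m_j).$$
Since $\sigma^\beta J\to(1-\theta)\kappa^p$ uniformly for $|y|\le R$, Step 2 gives $m_j\ge c2^{-j}$. Therefore $2^{j+1}i_{j+1}\ge2^ji_j+c$, and $i_j>0$ for large $j$. Then $J>0$ on $Q_j$. As $u>0$ on the bottom of $Q_j$, also $u>0$ on $Q_j$. ∎

Write $S_r=\{x:\operatorname{dist}(x,S(u_0))<r\}$.

**Proposition 8.** *Let $u_0\in\mathcal O$ and $\theta\in[\frac12,1)$. For every small $r>0$ there are a time $t_0>0$, constants $c,C>0$, a locally constant sign $\varsigma$ on $S_{3r}\Subset\Omega$, and a neighbourhood $\mathcal U$ of $u_0$ such that every $v_0\in\mathcal U$ satisfies $t_0<T(v_0)<\infty$ and*
$$\varsigma v\ge c,\quad\varsigma v_t\ge\theta|v|^p\quad\text{on }S_{2r}\times[t_0,T(v_0)),\qquad |v|\le C\quad\text{outside }S_r.\tag{8}$$
*These solutions are of type I with a uniform constant, and $T$ is continuous at $u_0$.*

*Proof.* Apply Proposition 7 with some $\theta'\in(\theta,1)$, and use the compactness of $S$. For small $r$ we obtain $t_0$, $\varsigma$ and $c$ such that $\varsigma u\ge2c$ and $\varsigma u_t-\theta|u|^p\ge2c$ on $\overline{S_{2r}}\times[t_0,T)$. Let $M$ bound $|u|$ outside $S_{r/2}$.

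We choose a small $\tau$, then $t_1<T$ close to $T$, and then $\mathcal U$. Put $J=\varsigma v_t-\theta|v|^p$. By continuous dependence we may assume the following:

* $T(v_0)>t_1$, and $|v-u|\le1$ up to time $t_1$;
* $\varsigma v\ge c$ and $J\ge c$ on $\overline{S_{2r}}\times[t_0,t_1]$.

Let $t_2\le\min\{T(v_0),t_1+\tau\}$ be maximal such that, for $t\in[t_1,t_2)$,
$$J>0\ \text{ on }\partial S_{2r},\qquad \sup_{\Omega\setminus S_r}|v|<M+4 .$$
Since $L_vJ\ge0$, we have $J\ge0$ in $S_{2r}$ up to time $t_2$. Integrating in time gives
$$c\le\varsigma v\le\kappa\big(\theta(t_2-t)\big)^{-\alpha}\quad\text{on }S_{2r}\times[t_0,t_2).\tag{9}$$
For small $\tau$ it follows that $|v|\le2^\alpha\kappa(t_2-t)^{-\alpha}$ on $\Omega\times[t_1,t_2)$. Lemma 4, on balls of radius $r/2$, now gives $|v|\le M+3$ outside $S_r$.

By interior estimates, $J$ then has a modulus of continuity on $\partial S_{2r}\times[t_0,t_2)$ independent of $\tau$, $t_1$ and $v_0$. So $J\ge c/2$ there if $\tau$ is small. Both conditions defining $t_2$ hold with a margin, and therefore $t_2=\min\{T(v_0),t_1+\tau\}$.

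Fix $a\in S$. Since $|w_a(0,s)|\to\kappa$, we may also assume $|v(a,t_1)|\ge\kappa(\frac32(T-t_1))^{-\alpha}$. Then (9) gives $t_2-t_1\le3(T-t_1)<\tau$. Hence
$$t_1<T(v_0)=t_2\le t_1+3(T-t_1).$$
As $t_1$ can be taken arbitrarily close to $T$, all assertions follow. ∎

### The sharp linear estimate

Take $\theta=\frac12$ and $v_0\in\mathcal U$, and let $\sigma=T(v_0)-t$. If $\eta\in C_c^\infty(S_{2r})$ is locally constant on $S_{3r/2}$, then (8) and interior estimates give
$$|L_v(\eta v_t)|=|2\nabla\eta\cdot\nabla v_t+v_t\Delta\eta|\le C\qquad(t\ge t_0).\tag{10}$$
Choose $\eta=\varsigma$ on $S_{3r/2}$, with $\varsigma\eta\ge0$. For $M\ge1$ put $\Psi_M=\eta v_t+M$. Then
$$M\le\Psi_M\le M+C\sigma^{-\beta},\qquad |v|^p\le C\Psi_M.$$
Since $1/p+1/\beta=1$, we have $M|v|^{p-1}=M^{1/\beta}M^{1/p}(|v|^p)^{1/\beta}\le CM^{1/\beta}\Psi_M$. Hence
$$L_v\Psi_M\ge-CM^{1/\beta}\Psi_M\qquad(t\ge t_0).\tag{11}$$

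Given $t'\ge t_0$, take $M=(T(v_0)/(T(v_0)-t'))^\beta$. The function $e^{CM^{1/\beta}(t-t')}\Psi_M/M$ is a supersolution, it is at least $1$, and its exponential factor is uniformly bounded. The potential $f'(v)$ is bounded on $[0,t_0]$. Thus every solution of $L_vz=0$ with bounded data satisfies, uniformly for $v_0\in\mathcal U$,
$$\|z(t)\|_\infty\le C\Big(\frac{T(v_0)-t'}{T(v_0)-t}\Big)^\beta\|z(t')\|_\infty\qquad(0\le t'\le t<T(v_0)).\tag{12}$$

### Proof of Theorem 3

We use only (12) and the type I bound, so $u_0$ may be replaced by any element of $\mathcal U$. We may assume $\mathcal E>0$.

Put $\delta(t)=\sigma^\beta\|U(t)-u(t)\|_\infty$ and $\gamma=\min\{1,p-1\}$. As long as $\delta\le\kappa\sigma$, we have $1+\|U\|_\infty^p\le C\sigma^{-\beta}$ and
$$|L_u(U-u)|\le|\mathcal R|+C\sigma^{-1}(\delta/\sigma)^\gamma|U-u|.$$
Duhamel's formula and (12) give
$$\delta(t)\le C_3\mathcal E+C_3\int_0^t(\delta/\sigma)^{1+\gamma}dt'.$$
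Suppose $\delta\le2C_3\mathcal E$ on $[0,t]$ and $T-t\ge K_0\mathcal E$. Then the last term is at most $C_3\gamma^{-1}(2C_3)^{1+\gamma}K_0^{-\gamma}\mathcal E$. For large $K_0$, a continuity argument therefore yields
$$\|U(t)-u(t)\|_\infty\le2C_3\mathcal E\sigma^{-\beta}\le\tfrac\kappa2\sigma^{-\alpha}\qquad\text{for }0\le t\le\min\{t_*,T-K_0\mathcal E\}.\tag{13}$$
On this interval, $\frac\kappa2\sigma^{-\alpha}\le\|U\|_\infty\le C\sigma^{-\alpha}$.

If $K$ is large, the hypothesis of the theorem implies $K_0\mathcal E<T$. It also implies $t_*<T-K_0\mathcal E$, since otherwise $\max\|U\|_\infty^{p-1}\ge(\kappa/2)^{p-1}/(K_0\mathcal E)$. Both conclusions now follow from (13). ∎

### Proof of Theorem 2

Assume (i). For $v_0,\hat v_0\in\mathcal U$, apply (13) with reference solution $v$ and $U=\hat v$. This gives
$$T(\hat v_0)\ge T(v_0)-K_0\|\hat v_0-v_0\|_\infty,$$
and (ii) follows by symmetry. Clearly (ii) implies (iii). Proposition 6 with $h=|u_0|$ shows that (iii) implies (i).

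For the last assertion, write $T(\lambda)=T(u_0+\lambda h)$. By comparison, $T(\lambda)\ge\min\{T(\lambda_1),T(\lambda_2)\}$ whenever $\lambda_1\le\lambda\le\lambda_2$. So $T(\lambda)$ is monotone on each of at most two intervals covering $\mathbb R$. By Lebesgue's theorem, it is differentiable at almost every point where it is finite. Proposition 6 applies at every such point. ∎

## 5. Tangent directions to the set of singularities

Let
$$\Sigma=\{(v_0,a):v_0\in\mathcal O,\ a\in S(v_0)\}.$$
By (8), $S(v_0)\subset S_r$ for $v_0$ near $u_0$. Hence $\Sigma$ is closed in $\mathcal O\times\mathbb R^n$. Fix $(u_0,a_0)\in\Sigma$. By symmetry, assume $\varsigma(a_0)=1$.

**Lemma 9.** *For every $\varepsilon>0$ there are $s_0$ and a neighbourhood of $(u_0,a_0)$ in $\Sigma$ on which the rescaled solutions satisfy $|w-\kappa|\le\varepsilon$ for $|y|\le1/\varepsilon$ and $s\ge s_0$.*

*Proof.* Let $(v_0^j,a_j)\to(u_0,a_0)$ in $\Sigma$, and let $s_j\to\infty$. A subsequence of $w_j(\cdot,s_j+\cdot)$ converges locally uniformly to an entire solution $W$. It satisfies (5). By (9) with $\theta\to1$, it also satisfies $0\le W\le\kappa$.

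With $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$,
$$\frac d{ds}\int W\rho=-\int(\alpha-W^{p-1})W\rho\le0 .$$
So along some sequence $s\to\infty$, $W(s)$ converges to a continuous function with values in $\{0,\kappa\}$. By (5), this function is $\kappa$. Hence $\int W\rho\ge\kappa$ for all $s$, and $W\equiv\kappa$. ∎

From now on $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $H^1$ refer to the measure $\rho\,dy$. The operator $\mathcal L$ is self-adjoint, with eigenvalue $-k/2$ on the Hermite polynomials of degree $k$. Recall that $\||y|g\|\le C\|g\|_{H^1}$. So if $V$ is bounded by a fixed constant and $|V|\le\varepsilon\le1$ for $|y|\le1/\varepsilon$, then
$$|\langle Vg,g'\rangle|\le C\varepsilon\|g\|_{H^1}\|g'\|_{H^1}.\tag{14}$$

Fix $r_0$ with $B(a_0,4r_0)\subset\Omega$. Fix $\chi_0\in C_c^\infty(B(0,2r_0))$ equal to $1$ on $B(0,r_0)$, and put $\chi(y,s)=\chi_0(ye^{-s/2})$. Call a function $Y(y,s)$ *slow* if
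$$\int^\infty e^{-s/2}\|\chi Y\|^2\,ds<\infty .$$
For functions bounded by $Ce^{Ks}$, this notion does not depend on the cutoff.

Let $\mathcal J$ be the identity on polynomials of degree at most $1$, and minus the identity on their orthogonal complement. Put $\mathfrak q(g)=\langle g,\mathcal Jg\rangle$.

**Lemma 10.** *Given $K$, there are $s_0,c,C$ and a neighbourhood $\mathcal N$ of $(u_0,a_0)$ in $\Sigma$ with the following property. Let $w,\hat w$ be the rescaled solutions of two points of $\mathcal N$, possibly equal, and let*
$$V=\int_0^1f'(w+\ell(\hat w-w))\,d\ell-\beta.$$
*Suppose that $Y_s=(\mathcal L+1+V)Y$ and $|Y|\le de^{Ks}$ for $s\ge s_1\ge s_0$ and $|y|<2r_0e^{s/2}$. If $Y$ is slow, then $Z=\chi Y$ satisfies*
$$\mathfrak q(Z(s_1))+c\int_{s_1}^\infty e^{-(s-s_1)/2}\|Z\|^2ds\le Cd^2e^{-s_1}.\tag{15}$$

*Proof.* We have $Z_s=(\mathcal L+1+V)Z+E$, where $E=-Y\Delta\chi-2\nabla\chi\cdot\nabla Y$ is supported in $|y|\ge r_0e^{s/2}$. Integration by parts and the decay of $\rho$ give $|\langle E,g\rangle|\le Cde^{-s}\|g\|_{H^1}$.

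The operator $\mathcal J$ is the sign of $\mathcal L+\frac34$, so
$$\langle(\mathcal L+\tfrac34)g,\mathcal Jg\rangle=\langle|\mathcal L+\tfrac34|g,g\rangle\ge c\|g\|_{H^1}^2.$$
By Lemma 9 and (14),
$$\frac d{ds}\mathfrak q(Z)-\frac12\mathfrak q(Z)=2\big\langle(\mathcal L+\tfrac34)Z+VZ+E,\ \mathcal JZ\big\rangle\ge c\|Z\|^2_{H^1}-Cd^2e^{-2s}.$$
Multiply by $e^{-s/2}$, and integrate from $s_1$ up to a sequence of times along which $e^{-s/2}\|Z\|^2\to0$. ∎

Define the linear space
$$\mathcal T(u_0,a_0)=\big\{(h,\nu,\tau)\in X\times\mathbb R^n\times\mathbb R:\ \sigma^\alpha(z_h+\nu\cdot\nabla u+\tau u_t)\text{ is slow}\big\},$$
where the function is written in similarity variables at $a_0$.

**Lemma 11.** *Let $(v_0^j,a_j)\to(u_0,a_0)$ in $\Sigma$.*

(a) *Any limit of vectors in $\mathcal T(v_0^j,a_j)$ belongs to $\mathcal T(u_0,a_0)$.*

(b) *Suppose also that $(\hat v_0^j,\hat a_j)\to(u_0,a_0)$ in $\Sigma$, that $0<d_j\to0$, and that*
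$$d_j^{-1}\big(\hat v_0^j-v_0^j,\ \hat a_j-a_j,\ T(\hat v_0^j)-T(v_0^j)\big)\to(h,\nu,\tau).$$
*Then $(h,\nu,\tau)\in\mathcal T(u_0,a_0)$.*

*Proof.* In (a), let $Y_j$ be the corresponding slow functions. By (12) and interior estimates, $|Y_j|\le Ce^s$.

In (b), let $Y_j=(\hat w_j-w_j)/d_j$. Each $Y_j$ is bounded, hence slow. For fixed small $\sigma$, the quantity
$$\|\hat v^j(T(\hat v_0^j)-\sigma)-v^j(T(v_0^j)-\sigma)\|_\infty$$
is $O(d_j)$. By Gronwall's inequality and the type I bound, it is at most $Cd_j\sigma^{-K}$ for all smaller $\sigma$. The shift $\hat a_j-a_j$ contributes at most $Cd_j\sigma^{-\alpha-1/2}$. So $|Y_j|\le Ce^{Ks}$ for some $C$ and $K$ independent of $j$.

In both cases Lemma 10 applies. For a fixed $s_1$, it bounds $\int_{s_1}^\infty e^{-s/2}\|\chi Y_j\|^2ds$ uniformly in $j$. By $C^1$ dependence on the data, $Y_j$ converges pointwise to $\sigma^\alpha(z_h+\nu\cdot\nabla u+\tau u_t)$, where $(h,\nu,\tau)$ is the limit vector. Fatou's lemma finishes the proof. ∎

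**Lemma 12.** *Let $X_0$ be a dense subspace of $X$.*

(a) *For $0<t_1<T$, the set $\{z_h(t_1):h\in X_0\}$ is dense in $X$.*

(b) *There is an $n$-dimensional subspace $H\subset X_0$ with $\mathcal T(u_0,a_0)\cap(H\times\{0\}\times\mathbb R)=\{0\}$.*

*Proof.* (a) Suppose a finite measure $\mu$ annihilates this set. Solve $-\phi_t=\Delta\phi+f'(u)\phi$ backward in time from $\phi(t_1)=\mu$. Then $\phi(t)\in L^2(\Omega)$ for $t<t_1$, and $\phi(0)=0$. Backward uniqueness for the Dirichlet heat equation with bounded potential [LM] gives $\phi\equiv0$. Hence $\mu=0$.

(b) Let $s_1$ be large, $\sigma_1=e^{-s_1}$ and $t_1=T-\sigma_1$. By (a), choose $k_1,\dots,k_n\in X_0$ with
$$\big\|z_{k_i}(t_1)-\sigma_1^{-\alpha-1/2}\chi_0(x-a_0)\,(x-a_0)_i\big\|_\infty\le1 .$$
For a unit vector $(\lambda_0,\dots,\lambda_n)$, put $Y=\sigma^\alpha(\lambda_0\sigma_1u_t+\sum_i\lambda_iz_{k_i})$. By (12), $|Y|\le Ce^s$ for $s\ge s_1$, with $C$ independent of $s_1$. As $s_1\to\infty$, uniformly in $\lambda$,
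$$\Big\|\chi Y(s_1)-\lambda_0\kappa^p-\sum_i\lambda_iy_i\Big\|\to0 .$$
So $\mathfrak q(\chi Y(s_1))\ge c>0$ for large $s_1$. By (15), no such $Y$ is slow. Take $H=\operatorname{span}(k_1,\dots,k_n)$. ∎

## 6. Identification of the stable profile

Call $(u_0,a_0)\in\Sigma$ *nondegenerate* if $\mathcal T(u_0,a_0)$ contains no vector $(0,\nu,0)$ with $\nu\ne0$. Equivalently,
$$\int^\infty e^{s/2}\|\chi\,\partial_\nu w\|^2ds=\infty\quad\text{for every unit vector }\nu.\tag{16}$$
By Lemma 11(a), nondegeneracy is an open condition on $\Sigma$.

**Proposition 13.** *A point of $\Sigma$ is nondegenerate if and only if (2) holds there.*

*Proof.* Assume $w\to\kappa$. If (2) holds, then $s\,\partial_\nu w\to-\frac\kappa{2p}y\cdot\nu$ in distributions. So $\|\chi\partial_\nu w\|\ge c/s$, which gives (16).

Conversely, assume (16). Put $g=\chi(w-\kappa)$ and
$$V=f'(\kappa+g)-\beta=\frac p\kappa g+O(g^2).$$
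For a unit vector $\nu$, put $G=\partial_\nu g$. Both $g$ and $G$ are bounded. Up to cutoff errors of norm $O(e^{-2s})$,
$$g_s=(\mathcal L+1)g+O(g^2),\qquad G_s=(\mathcal L+\tfrac12+V)G .$$
Write $G=G_0+G_1+G_2$ for the constant, linear and remaining Hermite components. Then $G_1=A\nu\cdot y$, where $A(s)=\int\nabla^2g\,\rho$ is symmetric and tends to $0$.

*Step 1: the linear component dominates.* Put
$$x_0=\|G_0\|,\qquad x_1=\|G_1\|=\sqrt2\,|A\nu|,\qquad x_2=\|G_2\|+e^{-s},\qquad x=x_0+x_1+x_2,$$
and let $\mu=C(\|(1+|y|)V\|+e^{-s})$, which tends to $0$. Project the equation for $G$, using (14) to absorb $\langle VG_2,G_2\rangle$. For large $s$, uniformly in $\nu$, we obtain almost everywhere
$$x_0'\ge\tfrac12x_0-\mu x,\qquad|x_1'|\le\mu x,\qquad x_2'\le-\tfrac13x_2+\mu x .\tag{17}$$

If $x_0>x_1+x_2$ at a large time, then $(x_0-x_1-x_2)'\ge x_0/4$ from then on. This contradicts boundedness. So $x_0\le x_1+x_2$ for large $s$.

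If $x_1\le x_2$ for all large $s$, then $x_2'\le(-\frac13+4\mu)x_2$. This gives $\|G\|=O(e^{-0.3s})$, contradicting (16). So $x_1>x_2$ at some arbitrarily large time. This inequality persists, because $(x_1-x_2)'>0$ whenever $x_2\le x_1\le2x_2$.

By continuity in $\nu$ and compactness of the sphere, $x_1>x_2$ for all $\nu$ and all large $s$. Thus $A$ is invertible and $x\le4x_1$. The operator norm $m=|A|$ satisfies
$$|(\log m)'|\le4\mu\to0.\tag{18}$$

*Step 2: quantitative bounds.* Let $\bar g=\int g\rho$. By Step 1 and the Gaussian Poincaré inequality, $\|g-\bar g\|\le Cm$. Hence $|\bar g|'\ge\frac12|\bar g|-Cm^2$ for large $s$. Since $\bar g$ is bounded, (18) gives $|\bar g|\le Cm^2$. So $\|g\|\le Cm$.

As $g$ is bounded, Hölder's inequality gives $\|(1+|y|)g\|\le C\|g\|^{3/4}$. Therefore $\mu\le Cm^{3/4}$. By (17),
$$(x_0/x_1)'\ge\tfrac12\,x_0/x_1-C\mu,\qquad(x_2/x_1)'\le-\tfrac13\,x_2/x_1+C\mu .$$
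Integrate the first inequality backward from infinity and the second forward, using (18). This yields $x_0+x_2\le Cm^{3/4}x_1$.

*Step 3: a Riccati equation.* By Step 2,
$$A'\nu=\tfrac12\int VG\,y\,\rho+O(e^{-2s})=\Big(\tfrac12\int V\,y\otimes y\,\rho\Big)A\nu+O(m^{3/2}|A\nu|).$$
Also $\frac12\int g\,y\otimes y\,\rho=2A+\bar gI$. With $b=2p/\kappa$, we conclude that
$$A'=bA^2+FA,\qquad|F|\le Cm^{3/2}.$$
The extreme eigenvalues of $A$ satisfy $\lambda'=b\lambda^2+o(m^2)$ almost everywhere. So $\lambda_{\max}+\lambda_{\min}$ eventually increases to $0$, and is therefore negative. Thus $m=-\lambda_{\min}$ and $m'=-(b+o(1))m^2$, which gives $m=O(1/s)$.

Now $(A^{-1})'=-bI-A^{-1}F$ with $|F|\le Cs^{-3/2}$. Gronwall's inequality gives $|A^{-1}|\le Cs$, and then $A^{-1}=-bsI+O(s^{1/2})$. Hence
$$sA\to-\frac\kappa{2p}I .$$

By Step 2 and the Poincaré inequality,
$$\big\|g-\tfrac12(Ay\cdot y-2\operatorname{tr}A)\big\|\le Cm^{7/4}.$$
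This proves (2) in $L^2_{\rm loc}$. The function $s(w-\kappa)$ solves a linear parabolic equation with coefficients bounded on bounded sets of $y$, uniformly in $s$. Interior estimates make the convergence locally uniform. ∎

## 7. Proof of Theorem 1

**Step 1: openness.** Let $(u_0,a_0)$ be nondegenerate. We claim that all pairs $(v_0,a)$, $(\hat v_0,\hat a)$ in $\Sigma$ near $(u_0,a_0)$ satisfy
$$|\hat a-a|\le C\|\hat v_0-v_0\|_\infty.\tag{19}$$
If not, apply Lemma 11(b) with $d_j=|\hat a_j-a_j|$. Since $T$ is locally Lipschitz, this produces $(0,\nu,0)\in\mathcal T(u_0,a_0)$ with $|\nu|=1$, a contradiction. In particular, nondegenerate blow-up points are isolated.

Now let $u_0\in\mathcal G$. Nearby data lie in $\mathcal O$. Their blow-up points are near $a_0$, hence nondegenerate, and unique by (19). So $\mathcal G$ is open, and the blow-up point is locally Lipschitz on it.

For the rest of the proof, let $X_0=\operatorname{span}(h_1,h_2,\dots)$. Call a subset of $X$ *negligible* if it is covered by countably many Borel sets, each of which meets every translate of some finite-dimensional subspace of $X_0$ in a Lebesgue null set.

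**Step 2: data in $\mathcal O$ with a degenerate blow-up point are negligible.** Fix $(u_0,a_0)\in\Sigma$ and take $H$ from Lemma 12(b). There is a neighbourhood $\mathcal N=\Sigma\cap(\mathcal U\times\overline B)$ of this point, with $\mathcal U\subset\mathcal O$ open and $B$ a ball, on which the following hold:

1. $\mathcal T(v_0,a)\cap(H\times\{0\}\times\mathbb R)=\{0\}$.
2. $\|\hat v_0-v_0\|_\infty\le C|\hat a-a|$ whenever $\hat v_0-v_0\in H$.

Property 1 follows from Lemma 11(a). If property 2 failed in every neighbourhood, we could apply Lemma 11(b) with $d_j=\|\hat v_0^j-v_0^j\|_\infty$. Since $T$ is locally Lipschitz and $H$ is finite-dimensional, this would give $(h,0,\tau)\in\mathcal T(u_0,a_0)$ with $0\ne h\in H$, which is impossible.

Fix any $v_0\in X$ and let
$$E=\{a:(v_0+h,a)\in\mathcal N\text{ for some }h\in H\}.$$
By property 2, $h=\Lambda(a)$ is a well-defined Lipschitz function on $E$. Extend it to a Lipschitz map $\Lambda:\mathbb R^n\to H$.

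Let $E'$ be the set of density points of $E$, lying in $E$, at which $D\Lambda$ exists and is invertible. Since $\dim H=n$, Rademacher's theorem and the area formula show that $\Lambda(E\setminus E')$ is null in $H$.

Let $a\in E'$ and $|\nu|=1$. Since $a$ is a density point, there are $a_j\in E$ tending to $a$ with $(a_j-a)/|a_j-a|\to\nu$. Lemma 11(b), at the point $(v_0+\Lambda(a),a)$, gives
$$(D\Lambda(a)\nu,\ \nu,\ \tau)\in\mathcal T(v_0+\Lambda(a),a)\quad\text{for some }\tau.$$
If $(0,\nu,0)$ also belonged to this space, then so would $(D\Lambda(a)\nu,0,\tau)$, contradicting property 1. So $(v_0+\Lambda(a),a)$ is nondegenerate.

The projection to $X$ of the degenerate points of $\mathcal N$ therefore meets $v_0+H$ in a null set. This projection is relatively closed in $\mathcal U$, hence Borel. Countably many such neighbourhoods cover the separable metric space $\Sigma$, which completes the step.

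**Step 3: $\mathcal O\setminus\mathcal G$ is negligible.** For $h\in X$, let $N_h$ be the Borel set of $v_0\in\mathcal O$ such that $\lambda\mapsto T(v_0+\lambda h)$ is not differentiable at $0$. By Theorem 2, $N_h$ meets every line parallel to $h$ in a null set.

Suppose $u_0\in\mathcal O\setminus\mathcal G$ has only nondegenerate blow-up points. We show that $u_0\in N_h$ for a nonempty open set of $h$. Letting $h$ range over a countable dense subset of $X_0$, and using Step 2, then proves the claim.

The set $S$ is finite by Step 1, and it contains two points $a\ne b$. Apply Proposition 8 with $\theta=\frac12$, and with $r$ so small that the balls of radius $3r$ around the points of $S$ are disjoint. Choose $\phi\in C_c^\infty(S_{2r})$ equal to $1$ on $B(a,3r/2)$ and to $-1$ on the rest of $S_{3r/2}$.

Let $\varepsilon>0$, and take $t_1\in(t_0,T)$ with $T-t_1<\varepsilon$. By Lemma 12(a), the set of $h$ satisfying
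$$\|z_h(t_1)-\phi u_t(t_1)\|_\infty<\varepsilon$$
is open and nonempty. For such $h$, let $v=v^\lambda$ have data $u_0+\lambda h$ and blow-up time $T(\lambda)$.

For small $|\lambda|$, (10) and (11) allow comparison with $e^{C(t-t_1)}(\varepsilon+C(t-t_1))\Psi_1$. This gives
$$|\partial_\lambda v-\phi v_t|\le C\varepsilon\Psi_1\qquad(t_1\le t<T(\lambda)),$$
with $C$ independent of $\varepsilon$. At $x=a$ and $x=b$ we have $\Psi_1\le C|v_t|$, by (8). So for small $\varepsilon$,
$$\partial_\lambda|v|\ge\tfrac12\partial_t|v|\quad\text{at }a,\qquad\qquad\partial_\lambda|v|\le-\tfrac12\partial_t|v|\quad\text{at }b .$$

Suppose $T'(0)$ exists. If $T'(0)>-\frac12$, then $T(\lambda)>T-\lambda/2$ for all small $\lambda>0$. The first inequality then gives
$$|v^\lambda(a,t-\lambda/2)|\ge|u(a,t)|\to\infty\quad\text{as }t\to T,$$
which contradicts $T(\lambda)>T-\lambda/2$. Hence $T'(0)\le-\frac12$. The same argument at $b$, with $-h$ in place of $h$, gives $T'(0)\ge\frac12$. This contradiction shows that $u_0\in N_h$.

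**Step 4: part (b).** Let $v_0=u_0+\sum_{j\ge0}\xi_jh_j$. For fixed $(\xi_j)_{j\ge1}$ we have $|u_0+\sum_{j\ge1}\xi_jh_j|\le h_0$. By Theorem 2, $v_0$ avoids the Borel set $\mathcal B\setminus\mathcal O$ for almost every $\xi_0$. By Fubini's theorem, it does so almost surely.

Every finite-dimensional subspace of $X_0$ lies in some $\operatorname{span}(h_1,\dots,h_N)$, and $(\xi_1,\dots,\xi_N)$ has a density. By Fubini's theorem again, $v_0$ almost surely avoids any given negligible set, and in particular $\mathcal O\setminus\mathcal G$. This proves (b).

**Step 5: density.** Let $u_0\in\mathcal B$. By symmetry, assume that $u$ is unbounded above; this is automatic if $u_0\ge0$. In (b), take $\xi_0$ uniform on $[\varepsilon,2\varepsilon]$ and the other $\xi_j$ uniform on $[-\varepsilon,\varepsilon]$. Then $v_0\ge u_0$, so $v_0\in\mathcal B$, and $\|v_0-u_0\|_\infty\le C\varepsilon$. By (b), $v_0\in\mathcal G$ almost surely. This proves both density statements. ∎
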